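\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1in]{geometry}
\parskip \medskipamount
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\Z}{\mathbb Z}
\newcommand{\bbP}{\mathbb P}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cT}{\mathcal T}
\newcommand{\ind}[1]{\mathbf 1(#1)}
\newcommand{\var}{\operatorname{Var}}
\newcommand{\tmix}{T_{\mathrm{mix}}}
\newcommand{\trel}{T_{\mathrm{rel}}}
\newcommand{\si}{\sigma}
\newcommand{\om}{\omega}
\newcommand{\La}{\Lambda}

\begin{document}
\title{Dynamics of the Low-Temperature Potts Model\\ with Monochromatic Boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the Glauber dynamics of the $q$-state ferromagnetic Potts model in a subset of the $n\times n$ square, when all boundary spins have the same color. For every $q\ge2$ and every temperature below the critical one, we show that the mixing time is polynomial in $n$. For the Ising model in a square, this was recently proved by Ganguly and Gheissari using monotonicity and censoring, neither of which is available when $q\geq 3$. Since the mixing time on the torus is $\exp(\Omega(n))$, a monochromatic boundary turns exponential mixing into polynomial mixing for every $q$.
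\end{abstract}

\section{Introduction}

Let $\La$ be a finite subset of $\Z^2$ and let $q\ge2$ be an integer. A configuration assigns a color $\si_v\in[q]=\{1,\dots,q\}$ to each vertex of $\Z^2$. We call color $1$ \emph{red} and color $2$ \emph{blue}. The Potts model in $\La$ at inverse temperature $\beta>0$ with \emph{red boundary} is the probability measure
\begin{equation}\label{gibbs}
\pi_\La^1(\si)=\frac1Z\exp\Big(\beta\sum_{\{u,v\}\in E_\La}\ind{\si_u=\si_v}\Big)
\end{equation}
on configurations that are red outside $\La$. Here $E_\La$ is the set of edges with at least one endpoint in $\La$. The critical point is $\beta_c=\log(1+\sqrt q)$ \cite{BD}, and for $\beta>\beta_c$ there is an ordered phase for each color.

A step of the \emph{Glauber dynamics} chooses a uniformly random vertex of $\La$ and resamples its color from $\pi^1_\La$, given all the other colors. If $Q$ is the transition matrix of this reversible chain, its \emph{mixing time} is
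$$
\tmix=\min\big\{t\,:\ \max_\si\|Q^t(\si,\cdot)-\pi^1_\La\|_{\mathrm{TV}}\le 1/4\big\}.
$$

On the $n\times n$ torus the ordered phases are separated by bottlenecks, and $\tmix=\exp(\Omega(n))$ for all $\beta>\beta_c$ \cite[Theorem 4]{GL}. A red boundary should destabilize every phase but one, and so restore polynomial mixing. Whether it does is a long-standing question for both the Ising and Potts models; see, e.g., the introduction of \cite{BCPSV}.

For the Ising model ($q=2$) in an $n\times n$ square, Martinelli \cite{M94} proved the bound $\exp(n^{1/2+o(1)})$ for large $\beta$. Martinelli and Toninelli \cite{MT} lowered it to $\exp(n^{o(1)})$, and Lubetzky, Martinelli, Sly and Toninelli \cite{LMST} obtained $n^{O(\log n)}$ for all $\beta>\beta_c$. Very recently, Ganguly and Gheissari \cite{GG} reached a polynomial bound. The last three works depend on the monotonicity of the Ising dynamics, which reduces the problem to two extremal initial states and allows updates to be censored \cite{PW}.

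For $q\ge3$ the dynamics is not monotone, and the initial state may contain an arbitrary network of interfaces among the different phases. Fast mixing with a monochromatic boundary is known for the nonlocal random-cluster and Swendsen--Wang dynamics \cite{BS,BCPSV}, and for the Glauber dynamics on Poisson trees \cite{CGG}. For the Glauber dynamics in $\Z^2$ there is the bound $\exp(O(n))$, which holds for every boundary condition \cite{M99}. To our knowledge, not even $\exp(n^{o(1)})$ was known for any $q\ge3$ and $\beta>\beta_c$. Here we prove a polynomial bound in the whole low-temperature regime.

\begin{theorem}\label{main}
For every integer $q\ge2$ and every $\beta>\beta_c$ there is a constant $C=C(\beta,q)$ such that, for all $n\ge2$ and all nonempty $\La\subset\{1,\dots,n\}^2$, the Glauber dynamics in $\La$ with red boundary satisfies $\tmix\le n^C$.
\end{theorem}

No assumption is made on the shape of $\La$. On the other hand, the exponent we obtain is large and depends on $\beta$ and $q$. We do not approach the value predicted by motion by mean curvature, which for a square is order $n^2$ updates per vertex.

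Our starting point is an idea used by Caputo, Martinelli, Sinclair and Stauffer \cite[Section 3.1]{CMSS} for lattice triangulations, which builds on \cite{CLMST}. They construct canonical paths only within a good set of configurations, whose defects have logarithmic size. Such a path sweeps a slab of logarithmic width across the system, so its congestion is polynomial. A burn-in argument then accounts for all other configurations. We use a sweep of this kind to translate a red--blue interface by one lattice unit. Repeating the translation from a sequence of warm starts drives the interface across $\La$. Chaining warm starts goes back to \cite{LS}, and is combined with censoring in \cite{GG}, where the interface is treated instead by Ornstein--Zernike theory and a multiscale recursion.

The main new ingredient is the burn-in, which has to work without monotonicity. We construct an auxiliary chain in which an arbitrary configuration stays dominated by a single blue region, for as long as the dominating configuration has no large cluster of a third color. Section \ref{overview} explains this in more detail.

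Section \ref{tools} collects the equilibrium results that we quote. Section \ref{paths} contains three general estimates based on canonical paths, and Section \ref{proof} proves Theorem \ref{main}.

\section{Main tools}\label{tools}

Fix $q\ge2$ and $\beta>\beta_c$. The positive constants $C,c$ depend only on $\beta,q$ and may change from line to line. It suffices to treat large $n$. Distances and diameters refer to the $\ell_\infty$ norm, and the position of an edge is its midpoint. We work in the tall rectangle
$$
R=\{1,\dots,n\}\times\{-H,\dots,H\},\qquad H=3n^2,
$$
and write $E=E_R$. The set of vertices outside $R$ with a neighbor in $R$ is denoted by $\partial R$.

\subsection{Boundary conditions}

A \emph{system} is a pair $(U,\tau)$, where $U\subset R$ and $\tau$ is a coloring of $\Z^2\setminus U$. Vertices outside $U$ are \emph{frozen}. The measure $\pi=\pi_U^\tau$ is defined as in \eqref{gibbs}, on configurations that agree with $\tau$ outside $U$. We write $\pi_U^i$ when $\tau\equiv i$. For $B\subset U$, let $\pi_Bf$ be the conditional expectation of $f$ given the colors outside $B$. With $\|\cdot\|$ denoting the $L^2$ norm, set
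$$
\cD(f)=\sum_{v\in U}\|f-\pi_{\{v\}}f\|^2 .
$$
For the system $(\La,1)$ the relaxation time is $\trel=|\La|\sup_f\var(f)/\cD(f)$. Every configuration has probability at least $e^{-Cn^2}$, so by \cite[Theorem 12.3]{LPW},
\begin{equation}\label{relmix}
\tmix\le Cn^2\,\trel .
\end{equation}

\subsection{The random-cluster representation}

The facts in this subsection are standard; see \cite{Gr}. For a finite set of edges $F$, we extend each $\om\in\{0,1\}^F$ by declaring all other edges open. The finite open clusters of the extension are called \emph{inner clusters}. Let $k(\om)$ be their number, let $|\om|$ be the number of open edges of $F$, and set
$$
\phi_F(\om)\propto(e^\beta-1)^{|\om|}q^{k(\om)},\qquad \phi=\phi_E .
$$
These measures satisfy the FKG inequality and are monotone in the states of conditioned edges. They also have \emph{finite energy}: given all other edges, an edge of $F$ takes either state with probability at least $c$. A \emph{dual path} is a path in the dual lattice that crosses only closed edges. The duals of the closed edges form a random-cluster model, which is subcritical since $\beta>\beta_c$.

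For $U\subset R$, define $\phi^{\mathrm w}_U$ on $\{0,1\}^{E_U}$ in the same way, counting only the clusters contained in $U$. It dominates $\phi$, and $\phi^{\mathrm w}_R=\phi$. The Edwards--Sokal coupling produces $\pi_U^\tau$ as follows. Sample $\om$ from $\phi_U^{\mathrm w}$, conditioned on the decreasing event that no open path in $E_U$ joins frozen vertices of different colors. A vertex joined to a frozen vertex by such a path takes its color. The remaining clusters receive independent uniform colors. Together with the FKG inequality, this gives
\begin{equation}\label{maxbc}
\pi_U^\tau(\si_v=i)\le\pi_U^i(\si_v=i)\le\pi_W^i(\si_v=i),\qquad v\in W\subset U,
\end{equation}
where the second inequality follows by applying the first in $W$.

\subsection{Key ingredients from \cite{A04} and \cite{DRT}}

We quote two forms of exponential decay. The first is the decay of connection probabilities in a wired box for the subcritical model \cite[Theorem 1.2]{DRT}, applied to the dual.

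\begin{lemma}\label{decay}
Let $F$ be a finite set of edges, $z$ a dual vertex and $k\ge1$. Condition $\phi_F$ on any states of the edges at distance more than $k$ from $z$. Then a dual path joins $z$ to distance $k$ with probability at most $Ce^{-ck}$.
\end{lemma}

A connected set of vertices that avoids the infinite cluster is surrounded by a dual cycle. Hence $\phi$ has an inner cluster of diameter at least $k$ with probability at most $Cn^3e^{-ck}$. For the same reason, for all $U\subset R$,
\begin{equation}\label{islands}
\pi_U^i\big(\si\ne i\text{ throughout some connected set of diameter at least }k\big)\le Cn^3e^{-ck}.
\end{equation}

The second form allows the path to run along the boundary. Alexander \cite{A04} proved that, in the planar random-cluster model, exponential decay of connectivities in infinite volume implies exponential decay in finite simply connected sets of edges, uniformly in the set and in the configuration outside it. If a finite set $V\subset\Z^2$ has connected complement, then the duals of the edges inside $V$ form a set with simply connected components. Forcing edges to be open only makes dual paths less likely, so his theorem gives the following.

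\begin{lemma}\label{alex}
Let $F$ be a finite set of edges, and let $V\subset\Z^2$ be finite with $\Z^2\setminus V$ connected. Condition $\phi_F$ on any states of the edges having an endpoint outside $V$. Then the probability that two dual vertices at distance $k$ are joined by a dual path crossing only edges with both endpoints in $V$ is at most $Ce^{-ck}$.
\end{lemma}

\section{Estimates via canonical paths}\label{paths}

Say that $B$ has \emph{width} at most $w$ if its vertices can be ordered so that at most $w$ edges join any initial segment to the rest of $B$. We begin with a classical bound; see \cite{M99}.

\begin{lemma}\label{width}
In any system $(U,\tau)$, if $B\subset U$ has width at most $w$, then $\|f-\pi_Bf\|^2\le C|B|e^{2\beta w}\cD(f)$.
\end{lemma}
\begin{proof}
Condition on the colors outside $B$, and join $\si$ to $\si'$ by changing the colors in the given order. Suppose that this path leaves the state $\eta$ by updating $v$. Let $\bar\eta$ agree with $\si$ before $v$ and with $\si'$ from $v$ on. Then $(\eta,v,\bar\eta)$ determines $(\si,\si')$, and $\pi(\si)\pi(\si')\le e^{2\beta w}\pi(\eta)\pi(\bar\eta)$. The paths have length at most $|B|$, and single-site conditional probabilities are at least $c$. The claim follows from the Cauchy--Schwarz inequality.
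\end{proof}

\subsection{Paths on a good event}

Let $\nu$ be a probability measure on the configurations of a system with measure $\pi$. We say that $\nu$ is \emph{tied to $\pi$ with exponent $a$} if, for all $f$,
\begin{equation}\label{tied}
|\nu(f)-\pi(f)|\le n^a\,\cD(f)^{1/2}+n^{-20}\|f\|_\infty .
\end{equation}

\begin{lemma}\label{goodpaths}
Let $\si^0,\dots,\si^k$, with $k\le n+1$, be random configurations of a system $(U,\tau)$, where $\si^0$ has law $\pi$ and $\si^k$ has law $\nu$. Suppose that an event $\cG$ of probability at least $1-n^{-21}$ satisfies:
\begin{enumerate}[i)]
\item on $\cG$, $\si^x$ and $\si^{x+1}$ agree outside a deterministic set $B_x\subset U$ of width at most $A\log n$;
\item $\bbP(\cG,\ \si^x=\eta)\le n^A\pi(\eta)$ for all $x$ and $\eta$.
\end{enumerate}
Then $\nu$ is tied to $\pi$ with an exponent depending only on $A,\beta,q$.
\end{lemma}
\begin{proof}
Put $f_x=f-\pi_{B_x}f$. On $\cG$ we have $f(\si^{x+1})-f(\si^x)=f_x(\si^{x+1})-f_x(\si^x)$. Therefore
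$$
|\nu(f)-\pi(f)|\le2\,\bbP(\cG^{\mathrm c})\|f\|_\infty+2n^A\sum_{x<k}\|f_x\|,
$$
and Lemma \ref{width} bounds each $\|f_x\|$.
\end{proof}

\subsection{Burn-in with an auxiliary chain}

The next lemma plays the role of \cite[Lemma 3.5]{CMSS}, but the burn-in may be carried out by a different chain. Let $\hat\pi$ be a probability measure on a finite set of pairs $(\si,\om)$, with first marginal $\pi=\pi_\La^1$. An \emph{$\ell$-local move} is a conditional expectation under $\hat\pi$ with respect to a $\sigma$-algebra that determines the colors outside some fixed box of radius $\ell+1$. We regard it as a Markov kernel.

\begin{lemma}\label{burnin}
Let $\ell\geq 1$, and let $K$ be a convex combination of products of at most $T$ $\ell$-local moves. Suppose that, for every $\si$, applying $K$ to the initial law $\hat\pi(\cdot\mid\si)$ gives a color marginal within total variation distance $1/16$ of $\pi$. Then the Glauber dynamics satisfies $\trel\le n^2T^2e^{C\ell}$.
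\end{lemma}
\begin{proof}
Let $f$ depend only on $\si$, with $\pi(f)=0$. If $P$ is an $\ell$-local move with box $B$, then Lemma \ref{width} gives
$$
\|f-Pf\|\le\|f-\pi_{B\cap\La}f\|\le e^{C\ell}\cD(f)^{1/2}.
$$
The moves are contractions, so $\|f-P_1\cdots P_kf\|\le\sum_i\|f-P_if\|$. Thus $\bar Kf=\hat\pi(Kf\mid\si)$ satisfies $\|f-\bar Kf\|\le Te^{C\ell}\cD(f)^{1/2}$.

The kernel $\bar K$ preserves $\pi$. The operator $\bar K-\pi$ has norm at most $2$ on $L^1(\pi)$ and at most $1/8$ on $L^\infty(\pi)$. By interpolation, its norm on $L^2(\pi)$ is at most $1/2$. Hence $\|f\|\le2\|f-\bar Kf\|$.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{proof}

\subsection{High-level overview}\label{overview}

By Lemma \ref{burnin}, it is enough to reach equilibrium with polynomially many $\ell$-local moves, where $\ell=O(\log n)$. There are three steps.

\emph{A substitute for monotonicity.} We add random-cluster edges to the non-red part of a configuration, and order states by inclusion of the resulting graphs. When we update an edge, we also resample the colors of the adjacent clusters that have diameter at most $\ell$. The order can then be violated in only one way: two large clusters of different colors meet in the \emph{upper} state. The lower state may be arbitrary.

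\emph{Moving an interface.} The upper state lives in $R$ and is always close to an equilibrium measure. It starts in the blue phase, and we lower a red--blue interface through $\La$ by changing the boundary condition one unit at a time. To show that the chain keeps up, we join a typical configuration to its vertical translate. At an intermediate point of the path, the part to the left of a column of logarithmic width has been translated and the part to the right has not. In the good ensemble, the interface can be repaired inside the column by closing $O(\log n)$ edges, which has polynomial cost.

\emph{Choosing $\ell$.} The number of moves needed is polynomial, with an exponent that does not depend on $\ell$. We can therefore choose $\ell$ last, so large that the upper state is unlikely ever to contain a large cluster of a third color. At the end, a chain started from the all-red state bounds our chain from below, and the two bounds meet.

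\subsection{The auxiliary chain}

From now on all frozen vertices are red or blue. The \emph{lift} $\hat\pi$ of a system $(U,\tau)$ is the law of the following pair $(\si,\om)$. Sample $\si$ from $\pi$. Independently open each edge of $E$ whose endpoints have the same non-red color, with probability $p=1-e^{-\beta}$. Equivalently,
$$
\hat\pi(\si,\om)\propto(e^\beta-1)^{|\om|}\exp\big(\beta\,\#\{e\in E:\text{both endpoints of $e$ are red}\}\big)
$$
on pairs in which every open edge joins equal non-red colors. This is the Edwards--Sokal measure with the red edges forgotten. In a lifted state no edge outside $E$ is open.

Let $G(\si,\om)$ be the uncolored graph formed by the non-red vertices and the open edges. We write $X\preceq Y$ if $G(X)\subset G(Y)$. Singling out one color in this way is familiar from the equilibrium correlation inequality of Chayes \cite{Ch} and from the algorithm of Chayes and Machta \cite{CM}.

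Fix $\ell\ge1$. For each $\alpha\in R\cup E$ we define a move $P_\alpha$.
\begin{enumerate}[i)]
\item For $v\in U$, the move $P_v$ resamples $\si_v$ given everything else. For frozen $v$ it does nothing.
\item For $e=\{u,v\}$, the move $P_e$ does nothing if $u$ or $v$ is red. Otherwise, let $K_u,K_v$ be the clusters of $u,v$ in $\om\setminus\{e\}$. Call such a cluster \emph{loose} if it lies in $U$ and has diameter at most $\ell$. The move resamples $\om_e$ and the colors of the loose clusters among $K_u,K_v$, given everything else and given that these colors are not red.
\end{enumerate}
Looseness is determined by the red set and $\om\setminus\{e\}$, which $P_e$ does not change. So each $P_\alpha$ is a conditional expectation under $\hat\pi$. The \emph{auxiliary chain} has kernel $P=N^{-1}\sum_\alpha P_\alpha$, where $N=|R|+|E|\le n^4$.

Call a state \emph{regular} if all its clusters with color in $\{3,\dots,q\}$ have diameter at most $\ell$.

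\begin{lemma}\label{order}
Let $X$ be a state of the system $(U,1)$, and $Y$ a state of a system $(U',\tau')$ in which $U\setminus U'$ is blue. If $X\preceq Y$ and $Y$ is regular, then for each $\alpha$ the moves $P_\alpha$ of the two systems can be coupled so as to preserve the order.
\end{lemma}
\begin{proof}
Consider first a vertex $v$. If $v\notin U$, it stays red in $X$. If $v\in U\setminus U'$, or if $v$ has an open edge in $Y$, it stays non-red in $Y$. In the remaining case $v$ has no open edge in either state. It then becomes red with probability $e^{\beta k}/(e^{\beta k}+q-1)$, where $k$ is its number of red neighbors. This number is at least as large in $X$ as in $Y$.

Now consider an edge $e=\{u,v\}$. We may assume that $u,v$ are non-red in $X$, and hence in $Y$. The move opens $e$ with probability
$$
\begin{cases}
p&\text{if $K_u=K_v$, or if neither is loose and their colors agree,}\\
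p'=\frac{e^\beta-1}{e^\beta+q-2}&\text{if $K_u\ne K_v$ and at least one is loose,}\\
0&\text{if neither is loose and their colors differ.}
\end{cases}
$$
Note that $p'\le p$. In $Y$, a non-red cluster that is not loose must be blue, so the third case does not occur. It remains to check that $Y$ is in the first case whenever $X$ is. If $K_u=K_v$ in $X$, the same holds in $Y$. If neither cluster is loose in $X$, then both have diameter more than $\ell$, because all frozen vertices of $X$ are red. The clusters containing them in $Y$ are then not loose, and both are blue.
\end{proof}

\begin{lemma}\label{warm}
Fix $a,M>0$. Let $\hat\nu\le M\hat\pi$ be a probability measure whose color marginal $\nu$ is tied to $\pi$ with exponent $a$. Then, for $t=\lceil n^{2a+48}\rceil$, large $n$ and every $\ell$, we have $\|\hat\nu P^t-\hat\pi\|_{\mathrm{TV}}\le n^{-9}$.
\end{lemma}
\begin{proof}
Let $\hat\cD(f)=\sum_\alpha\|f-P_\alpha f\|^2$ and $\bar f=\hat\pi(f\mid\si)$. Let $P_e^0$ resample $\om_e$ alone. It conditions on more than $P_e$ does, so $\|f-P^0_ef\|\le\|f-P_ef\|$. The edges are independent given $\si$, and therefore $\|f-\bar f\|^2\le\hat\cD(f)$.

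For $v\in U$, let $S_v$ resample $\si_v$ together with the four edges at $v$. Given the other variables, there are boundedly many states, with comparable weights. They are connected by $P_v$ and the four moves $P^0_e$, since one can close the edges, recolor $v$ and reopen. Hence $\|f-S_vf\|^2\le C\hat\cD(f)$. Since $S_v\bar f=\pi_{\{v\}}\bar f$, we have
$$
\|\bar f-\pi_{\{v\}}\bar f\|\le\|\bar f-f\|+\|f-S_vf\|,
$$
and so $\cD(\bar f)\le Cn^3\hat\cD(f)$. Applying \eqref{tied} to $\bar f$ gives
$$
|\hat\nu(f)-\hat\pi(f)|\le M\|f-\bar f\|+|\nu(\bar f)-\pi(\bar f)|\le n^{a+2}\hat\cD(f)^{1/2}+n^{-20}\|f\|_\infty .
$$
Now let $\rho=\hat\nu/\hat\pi$ and take $f=P^{2t}\rho$. The left-hand side equals $\|P^t\rho-1\|^2$, and $\|f\|_\infty\le M$. The spectrum of $P$ lies in $[0,1]$, so $\hat\cD(f)=N\langle\rho,(I-P)P^{4t}\rho\rangle\le NM^2/t$. Thus $\|P^t\rho-1\|^2\le2Mn^{-20}$.
\end{proof}

\subsection{Decay of correlations}

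We need a finite-volume form of ratio weak mixing \cite{A98}, and include its short proof.

\begin{lemma}\label{ratio}
Let $|F|\le n^4$, and let $F_1,F_2\subset F$ be at distance at least $k\geq 8$. For all configurations $\xi$ on $F_1$ and $\psi,\psi'$ on $F_2$,
$$
\phi_F(\xi\mid\psi)\le\exp(Cn^{12}e^{-ck})\,\phi_F(\xi\mid\psi').
$$
\end{lemma}
\begin{proof}
Take $e\in F_1$ and $e'\in F_2$, and let $\phi'$ be $\phi_F$ conditioned on the other edges of $F_1\cup F_2$. Then
$$
0\le\phi'(\om_e=0\mid\om_{e'}=0)-\phi'(\om_e=0\mid\om_{e'}=1)\le C|F|e^{-ck}.
$$
For the upper bound, condition on $\om_{e'}=0$ and reveal all edges whose duals touch the dual cluster of $e'$. The remaining edges have the same law as if all revealed edges were open. If $e$ is not revealed, it is therefore closed with probability at most $\phi'(\om_e=0\mid\om_{e'}=1)$. If $e$ is revealed, then some dual vertex at distance more than $k/4$ from $F_1\cup F_2$ is joined to distance $k/4$. Lemma \ref{decay} bounds the probability of this event.

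By finite energy, the quantity
$$
\log\frac{\phi_F(\xi\mid\psi)}{\phi_F(\xi\mid\psi')}-\log\frac{\phi_F(\xi'\mid\psi)}{\phi_F(\xi'\mid\psi')}
$$
is then at most $C|F|e^{-ck}$ in absolute value when $\xi,\xi'$ differ only at $e$ and $\psi,\psi'$ differ only at $e'$. Telescoping in both variables bounds it by $C|F|^3e^{-ck}$ in general. Finally, choose $\xi'$ with $\phi_F(\xi'\mid\psi)\le\phi_F(\xi'\mid\psi')$.
\end{proof}

Fix $r=\lceil C_1\log n\rceil$, with $C_1$ so large that $Cn^{12}e^{-cr}\le n^{-30}$ for the constants in Lemma \ref{decay}, \eqref{islands} and Lemma \ref{ratio}. Events that depend on sets of edges at distance at least $r$ are then independent under $\phi$, up to a factor $1+O(n^{-30})$.

We also obtain approximate translation invariance. If an event $A$ and a vertical translate $A'$ of it both depend only on edges at heights in $[-H+2r,H-2r]$, then
\begin{equation}\label{transl}
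\phi(A')=\big(1+O(n^{-30})\big)\phi(A).
\end{equation}
Indeed, $\phi(A')=\phi_{E'}(A)$ for a translate $E'$ of $E$. Both $\phi_E$ and $\phi_{E'}$ are mixtures of the measures $\phi_{E\cup E'}(\cdot\mid\psi)$, with $\psi$ a configuration on the symmetric difference of $E$ and $E'$.

The next lemma lets us freeze or release a single vertex.

\begin{lemma}\label{pin}
Let $v\in U\subset R$ and $i\in\{1,2\}$. Let $\nu$ be the law of a sample of $\pi_U^i$ after $\si_v$ is overwritten by $i$. Then $\pi^i_{U\setminus\{v\}}$ is tied to $\pi^i_U$, and $\nu$ is tied to $\pi^i_{U\setminus\{v\}}$, both with exponent $C$.
\end{lemma}
\begin{proof}
Let $B'$ be the box of radius $r$ around $v$, and let $B=B'\cap U$. Under $\pi_U^i$, let $S$ be the set of vertices joined to the complement of $B'$ by a path on which $\si\ne i$. Given $S$, its outer neighbors have color $i$. The vertices of $B$ that are neither in $S$ nor adjacent to it form a set $W$, on which the conditional law is $\pi^i_W$. By \eqref{maxbc} and \eqref{islands},
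$$
\pi^i_B(\si_v=i)-\pi_U^i(\si_v=i)\le\pi_U^i(v\in S)\le n^{-30}.
$$
By \eqref{maxbc} again, the function $\pi_U^i(\si_v=i\mid\si_{U\setminus B})$ exceeds its mean by at most $n^{-30}$. It is therefore within $2n^{-30}$ of its mean in $L^1$. Since $\pi^i_{U\setminus\{v\}}=\pi^i_U(\cdot\mid\si_v=i)$, Bayes' rule shows that $\pi_U^i$ and $\pi^i_{U\setminus\{v\}}$ can be coupled to agree outside $B$ with probability $1-O(n^{-30})$. Moreover, $\pi^i_{U\setminus\{v\}}\le C\pi_U^i$ and $\nu\le C\pi^i_{U\setminus\{v\}}$. Both claims now follow from Lemma \ref{goodpaths} with $k=1$.
\end{proof}

\subsection{The good ensemble}

Consider the dual vertices $a_h=(\frac12,h+\frac12)$ and $b_h=(n+\frac12,h+\frac12)$ on the two sides of $R$. We write $\leftrightarrow$ for connection by a dual path. Choose $j\in\{-H,\dots,H\}$ to maximize $\phi(a_0\leftrightarrow b_j)$, and let $g$ be the maximum. This choice will spare us any use of the surface tension.

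Call a dual path \emph{short} if its diameter is less than $n^{3/2}$. Finite energy and Lemma \ref{decay} give
\begin{equation}\label{short}
g\ge e^{-Cn},\qquad\phi(\text{some dual path is not short})\le e^{-cn^{3/2}}.
\end{equation}
In particular, $|j|<n^{3/2}$. For $|h|\le n^2$, let $D_h=\{a_h\leftrightarrow b_{h+j}\}$. Restricting to short paths and using \eqref{transl}, we find that
\begin{equation}\label{Dh}
\phi(D_h)=\big(1+O(n^{-30})\big)g .
\end{equation}

Define a boundary condition $\tau^h$ outside $R$ as follows. A vertex $v$ is blue if $v_1\le0$ and $v_2\le h$, or if $v_1\ge1$ and $v_2\le h+j$. Otherwise it is red. Put $\mu_h=\pi_R^{\tau^h}$. By planar duality, the edge marginal in the Edwards--Sokal coupling for $\mu_h$ is $\phi^h=\phi(\cdot\mid D_h)$.

We first show that no third color forms a long layer along the interface.

\begin{lemma}\label{bubbles}
For $|h|\le n^2$, the $\phi^h$-probability that some inner cluster has diameter at least $k$ is at most $Cn^6e^{-ck}$.
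\end{lemma}
\begin{proof}
For $i=1,2$, let $A_i$ consist of the frozen vertices of color $i$ and the vertices joined to them by open paths in $E$. On $D_h$, the sets $A_1,A_2$ are disjoint, infinite and connected. Let $V_i$ be the component of $\Z^2\setminus A_{3-i}$ that contains $A_i$.

An inner cluster of diameter at least $k$ lies in a component $W$ of $R\setminus(A_1\cup A_2)$. Both $W$ and its complement are connected. Hence the edges leaving $W$, which are all closed, are dual to a simple cycle of diameter at least $k$. Two disjoint connected sets outside a cycle cannot join interlaced pairs of its points. So the edges leading to $A_1$ form one arc of the cycle, and those leading to $A_2$ form the complementary arc. For some $i$, the arc corresponding to $A_i$ has diameter at least $k/2$. Then $W\subset V_i$, and this arc crosses only edges with both endpoints in $V_i$.

The event $D_h\cap\{V_i=V\}$ is determined by the edges having an endpoint outside $V$. When it is nonempty, $\Z^2\setminus V$ is infinite and connected. Therefore $V\cap([0,n+1]\times[-H-1,H+1])$ has connected complement. We apply Lemma \ref{alex} to this set and sum over pairs of dual vertices.
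\end{proof}

Next we show that the interface occupies little of any narrow column. For $1\le x\le n$, the \emph{cells at $x$} are the nonempty sets
$$
R\cap\big([x-r,x+r]\times[ir,(i+1)r)\big),\qquad i\in\Z.
$$
There are fewer than $n^2$ of them. A cell is \emph{bad} if some dual vertex within distance $2$ of it is joined to distance $r$ by a dual path. The \emph{good ensemble} $\cT$ is the set of $\om$ in which all dual paths are short and, for each $x$, fewer than $4m$ cells at $x$ are bad.

\begin{lemma}\label{ensemble}
There is a constant $m=m(\beta,q)$ such that $\phi^h(\cT)\ge1-n^{-25}$ for all $|h|\le n^2$.
\end{lemma}
\begin{proof}
Fix $x$, and consider the vertical lines with abscissas $\max(\frac12,x-3r-\frac12)$ and $\min(n+\frac12,x+3r+\frac12)$. Let $L$ be the event that a dual path from $a_h$ reaches the first line. Let $L'$ be the event that a dual path from $b_{h+j}$ reaches the second. Paths are stopped when they first hit the line, and may have length zero. Then $D_h\subset L\cap L'$, and $L\cap L'$ depends only on edges at horizontal distance at least $3r$ from $x$.

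Among any $4m$ cells there are $m$ whose indices are congruent modulo $4$. Applying Lemma \ref{decay} to these cells one after another gives
\begin{equation}\label{manybad}
\phi(\text{at least $4m$ cells at $x$ are bad}\mid L\cap L')\le(Cn^2r^2e^{-cr})^m\le n^{-m}.
\end{equation}

Let $L_z$ and $L'_{z'}$ be the events that $L$ and $L'$ are realized by short paths ending at $z$ and $z'$. Lemma \ref{ratio} gives $\phi(L_z\cap L'_{z'})\le2\phi(L_z)\phi(L'_{z'})$. Translate $L_z$ vertically so that its path starts at $a_0$. Then translate $L'_{z'}$ vertically so that the two paths end at the same height. Closing at most $6r+1$ further edges joins the paths, and so connects $a_0$ to some $b_{j'}$ with $|j'|\le2n^{3/2}$. By \eqref{transl}, the FKG inequality, finite energy and the choice of $j$,
$$
\phi(L_z)\phi(L'_{z'})\le e^{Cr}\phi(a_0\leftrightarrow b_{j'})\le e^{Cr}g .
$$
Summing over $z,z'$ and using \eqref{short} and \eqref{Dh}, we get $\phi(L\cap L')\le n^C\phi(D_h)$, with $C$ independent of $m$. The event in \eqref{manybad} thus has $\phi^h$-probability at most $n^{C-m}$. We conclude by taking $m$ large, summing over $x$, and using \eqref{short} once more.
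\end{proof}

\subsection{Moving the interface}

\begin{lemma}\label{sweep}
Let $-n^2\le h<n^2$. Let $\nu$ be the law of a sample of $\mu_{h+1}$ after its colors outside $R$ are overwritten by $\tau^h$. Then $\nu$ is tied to $\mu_h$ with exponent $C$.
\end{lemma}
\begin{proof}
We construct a path $\si^0,\dots,\si^{n+1}$ as in Lemma \ref{goodpaths}. Let $\theta$ be the upward translation by one unit. The \emph{core} is the set of edges of $E$ at heights in $[-H+3r,H-3r]$. Let $\om=\om^0$ have law $\phi^h$.

\emph{Translating the left part.} For $1\le x\le n$, let $F_x^-$ be the set of core edges whose endpoints both have abscissa less than $x-r$. Let $F_x^+$ be the set of those whose endpoints both have abscissa greater than $x+r$. Define $\tilde\om^x$ to be $\theta\om$ on $F_x^-$ and $\om$ on $F_x^+$, and sample its other edges from $\phi$ given these. If $\om$ had law $\phi$, then by Lemma \ref{ratio} and \eqref{transl} the law of $\tilde\om^x$ would be at most $2\phi$. Since $\phi^h\le\phi/\phi(D_h)$, we obtain
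\begin{equation}\label{tilde}
\bbP(\tilde\om^x=\eta)\le2\phi(\eta)/\phi(D_h)\qquad\text{for all }\eta .
\end{equation}

\emph{Repairing the interface.} Suppose that $\om\in\cT$, and choose a simple dual path $\gamma$ of $\om$ from $a_h$ to $b_{h+j}$. Extend it by horizontal half-lines at both ends. Let $s$ be the coloring of $\Z^2$ that is blue below this curve and red above it. On $\partial R$ we have $s=\tau^h$ and $\theta s=\tau^{h+1}$. Let $W_x$ be the union of the bad cells of $\om$ at $x$. Set $s^x=\tau^h$ outside $R$, and for $v\in R$ set
$$
s^x(v)=\begin{cases}(\theta s)(v)&\text{if }v_1<x-r,\\ 1&\text{if }v\in W_x,\\ s(v)&\text{otherwise.}\end{cases}
$$
We obtain $\om^x$ from $\tilde\om^x$ by closing every edge of $E$ whose endpoints differ in $s^x$. Then $\om^x\in D_h$.

We claim that this changes only edges in the set $\Sigma(W_x)$ formed by the edge boundary of $W_x$ and the edge of $E$ at $(0,h+1)$. Let $e\in E$ be any other edge whose endpoints differ in $s^x$. If both endpoints lie to the left of $x-r$, then $e$ is crossed by $\theta\gamma$. If both lie to the right of $x+r$, then $e$ is crossed by $\gamma$. In either case $e$ is a core edge, because $\gamma$ is short, and it is already closed in $\tilde\om^x$.

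In the remaining case $e$ has an endpoint $u$ in a cell at $x$. Neither endpoint is in $W_x$, because $s^x$ is constant on $W_x$ and $e\notin\Sigma(W_x)$. Every vertex of $\gamma$ is joined to distance $r$, so none is within distance $2$ of $u$. It follows that $s$ and $\theta s$ take one common value at both endpoints of $e$. The same is then true of $s^x$, a contradiction. This proves the claim.

There are at most $n^{8m}$ possibilities for $W_x$, and $|\Sigma(W_x)|\le Cmr$. By \eqref{tilde} and finite energy,
\begin{equation}\label{congestion}
\bbP(\om\in\cT,\ \om^x=\eta)\le2n^{8m}e^{Cmr}\phi^h(\eta)\le n^C\phi^h(\eta).
\end{equation}

\emph{The last step.} The event that a short path realizes $D_{h+1}$ is the translate of the same event for $D_h$, and it depends only on the core. By \eqref{transl}, \eqref{short} and \eqref{Dh}, we can therefore sample $\om^{n+1}$ from $\phi^{h+1}$ so that it agrees with $\theta\om$ on the core with probability $1-O(n^{-30})$. When this happens and $\om\in\cT$, the path $\theta\gamma$ is a dual path of $\om^{n+1}$. Put $s^0=s$ and $s^{n+1}=\theta s$.

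\emph{Adding the colors.} Attach independent uniform labels in $[q]$ to the vertices, independently of all edges. For $0\le x\le n+1$, let $\si^x$ on $R$ be the Edwards--Sokal coloring of $\om^x$ in which each inner cluster takes the label of its lexicographically first vertex. Here we use the boundary condition $\tau^h$ for $x\le n$, and $\tau^{h+1}$ for $x=n+1$. Outside $R$ we always set $\si^x=\tau^h$. If $\om\notin\cT$, the intermediate configurations are arbitrary. Thus $\si^0$ has law $\mu_h$ and $\si^{n+1}$ has law $\nu$.

Let $r_1=\lceil C_2\log n\rceil\ge5r$. Let $\cG$ be the event that $\om\in\cT$, that $\om^{n+1}=\theta\om$ on the core, and that all inner clusters of all the $\om^x$ have diameter less than $r_1$. By Lemmas \ref{bubbles} and \ref{ensemble} and by \eqref{congestion}, we have $\bbP(\cG)\ge1-n^{-21}$ if $C_2$ is large. Condition ii) of Lemma \ref{goodpaths} follows from \eqref{congestion}, and from the bound $\nu\le C\mu_h$, which holds because $\tau^h$ and $\tau^{h+1}$ differ at only two vertices of $\partial R$.

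For condition i), let $\Gamma_x$ be the union of $\partial R$ and the line $\{v_1=x\}$, for $0\le x\le n$. Let $B_x$ be the set of vertices of $R$ within distance $2r_1$ of $\Gamma_x$. It consists of two horizontal strips and at most three vertical strips. Ordering the strips one after another, each along its length, shows that $B_x$ has width $O(r_1)$.

On $\cG$, the pairs $(\om^x,s^x)$ and $(\om^{x+1},s^{x+1})$ agree at all edges and vertices of $R$ at distance more than $4r$ from $\Gamma_x$. Let $v\in R\setminus B_x$. If $v$ is in an inner cluster of one of $\om^x,\om^{x+1}$, then it has the same cluster in the other, and so the same color. Otherwise $v$ is joined to $\partial R$ in both, and
$$
\si^x_v=s^x(v)=s^{x+1}(v)=\si_v^{x+1}.
$$
This proves i), and Lemma \ref{goodpaths} applies.
\end{proof}

At the two extreme heights the interface has almost no effect on $\La$.

\begin{lemma}\label{ends}
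The marginals on $\La$ of $\mu_{n^2}$ and $\pi_R^2$ are within total variation distance $n^{-9}$. The same holds for $\mu_{-n^2}$ and $\pi_R^1$.
\end{lemma}
\begin{proof}
Let $h=n^2$; the other case is symmetric. A short path from $a_h$ stays above height $n^2/2$. By Lemma \ref{ratio} and \eqref{short}, we can couple $\phi^h$ and $\phi$ to agree at heights in $[-2n,2n]$, with probability $1-O(n^{-30})$. With a further error of the same order, all dual paths are short and, by Lemmas \ref{decay} and \ref{bubbles}, all inner clusters have diameter less than $n/2$. The inner clusters meeting $\La$ then coincide, and we color them identically. All other vertices of $\La$ are blue in both samples.
\end{proof}

\subsection{Completing the proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $a$ be the largest of the exponents in Lemmas \ref{pin} and \ref{sweep}, and let $t$ be as in Lemma \ref{warm}. Neither depends on $\ell$. Let $X$ be the auxiliary chain of the system $(\La,1)$, started from $\hat\pi^1_\La(\cdot\mid\si)$ for an arbitrary $\si$. We couple $X$ with two companions $Y$ and $Z$, whose systems change in four phases.
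\begin{enumerate}[1.]
\item $Y$ has system $(U,2)$, where $U$ grows from $\emptyset$ to $R$ one vertex at a time.
\item $Y$ has system $(R,\tau^h)$, where $h$ decreases from $n^2$ to $-n^2$ in unit steps.
\item $Y$ has system $(U,1)$, where $U$ shrinks from $R$ to $\La$ one vertex at a time.
\item $Y$ runs in equilibrium with system $(\La,1)$. Meanwhile $Z$ has system $(U,1)$, where $U$ grows from $\emptyset$ to $\La$ one vertex at a time.
\end{enumerate}
Initially $Y$ is all blue, with edges open independently with probability $p$, so we can arrange that $X\preceq Y$. At the start of phase 4, $Z$ is all red, so $Z\preceq X$. Note that the relation $X\preceq Y$ involves only the vertices of $\La$ and the edges between them.

Each change of system within a phase begins a \emph{stage}. At that moment the companion concerned is distributed exactly as the lift of its old system. If the change freezes a vertex or recolors frozen vertices, we give these vertices their new colors and close the edges at them. They lie outside $\La$, so the order is unaffected. Only boundedly many variables in $R\cup\partial R$ and $E$ are involved, so the weights and the partition function change by bounded factors. The resulting law is therefore at most $M\hat\pi$, where $\hat\pi$ is the lift of the new system and $M=M(\beta,q)$. The same bound holds when a vertex is released. In all cases the color marginal is tied to the new system, by Lemma \ref{pin} or Lemma \ref{sweep}.

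We then run all chains for $t$ steps, with the same choices of $\alpha$, using the coupling of Lemma \ref{order} whenever it applies. In phase 4 the couplings of $(Z,X)$ and $(X,Y)$ are glued along $X$. At the end of the stage we replace the companion by an exact sample of $\hat\pi$. By Lemma \ref{warm}, this can be done so that it changes with probability at most $n^{-9}$. Between phases 1 and 2, and between phases 2 and 3, we likewise replace $Y$ by an exact sample of the next lift. By Lemma \ref{ends}, its restriction to $\La$ changes with probability at most $n^{-9}$.

There are at most $20n^3$ stages, so $X$ makes a deterministic number $T\le20n^3t$ of steps. At every step the law of $Y$ is at most $M$ times the lift of its current system. Let $\mathcal A$ be the event that:
\begin{enumerate}[i)]
\item no replacement changes a companion in $\La$;
\item $Y$ is regular at all times;
\item throughout phase 4, including its end, all clusters of $Y$ have diameter at most $\ell$.
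\end{enumerate}
In phase 2 a cluster of a third color is an inner cluster of the Edwards--Sokal coupling, so Lemma \ref{bubbles} applies. In the other phases we use \eqref{islands}. This gives
$$
\bbP(\mathcal A^{\mathrm c})\le(20n^3+2)n^{-9}+CTn^6e^{-c\ell}\le n^{-5},
$$
where we now choose $\ell=\lceil C_3\log n\rceil$ with $C_3$ large. On $\mathcal A$, Lemma \ref{order} keeps $X\preceq Y$ at all times. By iii), $X$ is then regular throughout phase 4, so the same lemma also keeps $Z\preceq X$.

At the end, $Y$ and $Z$ both have law $\hat\pi^1_\La$, and $G(Z)\subset G(X)\subset G(Y)$ on $\mathcal A$. Let $|G|\le3n^2$ denote the total number of vertices and edges of such a graph. Then
$$
0=\mathbb E\big[|G(Y)|-|G(Z)|\big]\ge\bbP\big(\mathcal A,\ G(Z)\ne G(Y)\big)-3n^{-3}.
$$
So with probability at least $1-4n^{-3}$ we have $G(X)=G(Y)$, and all clusters of this graph have diameter at most $\ell$.

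It remains to match the colors. For each $v\in\La$ in turn, if $v$ is non-red and its cluster has diameter at most $\ell$, give that cluster a uniform color in $\{2,\dots,q\}$. Use the same random colors for $X$ and $Y$. These are $\ell$-local moves, so $Y$ keeps the law $\hat\pi_\La^1$. On the event above they make $X$ equal to $Y$.

The moves $P_\alpha$ of the system $(\La,1)$ are also $\ell$-local. Lemma \ref{burnin} therefore gives
$$
\trel\le n^2(T+n^2)^2e^{C\ell}\le n^C,
$$
and the theorem follows from \eqref{relmix}.
\end{proof}

\end{document}
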